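\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,algorithm,algorithmic,fullpage}
\newtheorem{THEO}{Theorem}
\newtheorem{LEMM}{Lemma}
\newtheorem{DEFI}{Definition}
\newtheorem{COROLLARY}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\begin{document}
\title{{\bf Signal Recovery on the Low-Rank and Sparse Manifolds:\\ The Algorithmic Threshold of Robust PCA}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an $n\times n$ matrix of rank $\rho n$ with uniformly random singular vectors, in which a fraction $s$ of the entries are corrupted by independent symmetric errors. We analyze Extrinsic SPIN (ESPIN), a first-order iteration that costs one singular value decomposition per step and needs no knowledge of either component. As $n\to\infty$, ESPIN recovers the matrix to any fixed precision whenever $\rho(2-\rho)<I(s)$, where $I(s)$ is the least Fisher information of an $s$-sparse variable in unit Gaussian noise. Thus the low-rank component costs only its dimension, which is well below the cost predicted for convex relaxation. The condition is sharp for polynomial estimators: when it is reversed, there are instances on which no polynomial of bounded degree succeeds. More generally, we compute the limiting error of ESPIN for any spectrum and any symmetric error law. For matrices with Gaussian factors and light-tailed errors of infinite support, we prove that it is the least error attainable by polynomials of bounded degree.
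\end{abstract}

\section{Introduction}

\subsection{Separating a low-rank matrix from a sparse one}

Many inverse problems ask us to split an observed signal into two components that lie on different low-dimensional manifolds. Hegde and Baraniuk~\cite{spin} showed that a simple first-order method, SPIN, does so when the secants of the two manifolds are nearly orthogonal. They closed by asking whether any similar method can handle robust principal component analysis (PCA), where one observes
\begin{equation}\label{eq:model}
Y=A+B,
\end{equation}
or affine measurements of this sum, with $A$ of low rank and $B$ sparse.

We ask how far such methods can go. The question is decided in the regime where $A\in\real^{n\times n}$ has rank $\rho n$ and $B$ has $sn^2$ nonzero entries. The two manifolds then have dimensions $\rho(2-\rho)n^2$ and $sn^2$. There are three obstacles.

\begin{enumerate}
\item (Coherence) The manifolds intersect, and each fills a constant fraction of the ambient dimension. No estimate that is uniform over secants can locate the threshold.
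\item (Dependence) Sharp analyses of demixing usually insert a random $n^2\times n^2$ matrix between the components. Model (\ref{eq:model}) has none. An iteration applies entrywise and spectral nonlinearities to the same data over and over.
\item (Optimality) An estimator might use patterns in $Y$ that neither kind of operation detects. A converse must rule these out.
\end{enumerate}

Let $J(\cdot)$ denote Fisher information for location, let $g$ be a standard Gaussian variable, and put
\[
I(s)=\inf\{J(b+g):\ b\text{ symmetric and independent of }g,\ \Pr(b\neq0)\le s\}.
\]
The number $1-I(s)$ is the minimax risk of estimating a sparse normal mean~\cite{bickel,djm}. We prove the following statement in Section~\ref{sec:alg}. The model is defined precisely in Section~\ref{sec:ass}.

\begin{THEO}[Recovery threshold]\label{thm:threshold}
Let $\rho,s\in(0,1)$. Let $A$ have rank at most $(\rho+o(1))n$ and uniformly random singular vectors. Let $B$ have i.i.d.\ symmetric entries that are nonzero with probability at most $s$.
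\begin{enumerate}
\item[(i)] Suppose $\rho(2-\rho)<I(s)$. For every limiting spectrum of $A$, every law of the errors, and every $\epsilon>0$, Algorithm~\ref{alg} with a large enough dictionary returns, after $O(\log(1/\epsilon))$ iterations, a matrix $Z$ with $\|Z-A\|_F\le\epsilon\|A\|_F$, with probability tending to one.
\item[(ii)] Suppose $\rho(2-\rho)>I(s)$. Then there are such a model, with bounded errors, and a constant $c>0$ with the following property. For every fixed $D$, each estimator $P(Y)$ whose entries are polynomials of degree at most $D$ in the entries of $Y$ has $\E\|P(Y)-A\|_F^2\ge(c-o(1))\E\|A\|_F^2$.
\end{enumerate}
\end{THEO}

For example, the risk of soft thresholding gives $1-I(0.1)\le0.329$. So with a tenth of the entries corrupted, ESPIN recovers matrices of rank $0.42n$. The statistical dimension formula~\cite{almt} predicts that optimally tuned convex demixing stops near $0.26n$.

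Theorem~\ref{thm:threshold} is the worst case of a finer result. For each spectrum and each error law, the error of ESPIN obeys a scalar recursion that alternates classical and free Fisher information (Theorem~\ref{thm:main}). When $A$ has Gaussian factors, the same recursion bounds the error of every polynomial estimator from below (Theorem~\ref{thm:opt}). Section~\ref{sec:app} extends the recovery guarantee to dense noise, missing entries and compressive measurements.

\subsection{Prior Work}

Convex programming separates low-rank and sparse matrices exactly under incoherence conditions~\cite{cspw,clmw}, also from compressive measurements~\cite{cpcp}. With a constant fraction of errors, the guarantee of~\cite{clmw} reaches rank of order $n/\log^2n$ at most. Nonconvex projection methods~\cite{altproj,tv} answer the question of~\cite{spin} for small rank $r$, but the fraction of errors that they tolerate vanishes as $r$ grows. These results allow deterministic singular vectors and give exact recovery, which ours do not. Sharp thresholds for convex demixing are proved in~\cite{almt,mt} after a random rotation of the whole space $\real^{n\times n}$.

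The best achievable error at linear rank has been studied in statistical physics. Kabashima et al.~\cite{kkmsz} proposed a solution covering robust PCA, and Maillard et al.~\cite{mkmz} argued that its assumptions fail in this regime. Gaussian noise is well understood through rotationally invariant estimators~\cite{babp,troiani}, which Semerjian~\cite{sem} rederived using low-degree polynomials. We know of no published proof of an optimal error formula at linear rank for general entrywise noise.

The design of our iteration is not new. Its divergence constraint comes from orthogonal and vector approximate message passing (AMP)~\cite{oamp,vamp}. Turbo message passing applies this principle to compressive robust PCA~\cite{xyy,hmy}, with a state evolution that, to our knowledge, rests on a Gaussian model for the errors. We fit the nonlinearities by score matching~\cite{hyv}. Our contributions are a proof of state evolution without a random mixing matrix, the threshold, and the converse.

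The analysis uses graph matrices~\cite{gm}. Related expansions describe first-order methods with vector iterates~\cite{jp,gjkp}, and have recently given sharp bounds for random semidefinite programs~\cite{px,ell}. Theorem~\ref{thm:opt} is an analogue at linear rank of the theorem of Montanari and Wein~\cite{mw} for rank one. Its proof borrows the conditioning argument of Schramm and Wein~\cite{sw}.

\subsection{Setup}

For $n\times n$ matrices write $\langle X,X'\rangle=n^{-2}\operatorname{tr}(X^TX')$ and $|X|^2=\langle X,X\rangle$. The letter $G$ denotes a matrix of independent standard Gaussians. The scalars $\sigma,\tau,\Delta$ are variances.

For a function $\phi$, the matrix $\phi(X)$ is formed entrywise. If $X=\sqrt n\sum_i s_iu_iv_i^T$ is a singular value decomposition and $\psi$ is odd, we put
\[
\psi[X]=\sqrt n\sum_i\psi(s_i)u_iv_i^T,\qquad \mu[X]=\frac1{2n}\sum_i(\delta_{s_i}+\delta_{-s_i}).
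\]
If $\psi$ is Lipschitz, then $X\mapsto\psi[X]$ is Lipschitz for $|\cdot|$ with the same constant. For a symmetric law $\lambda$ and a $C^1$ function $\psi$, let
\[
\dv_\lambda\psi=\iint\frac{\psi(x)-\psi(y)}{x-y}\,d\lambda(x)\,d\lambda(y).
\]
By the formula in~\cite{cst}, the divergence of $X\mapsto\psi[X]$ is $n^2\dv_{\mu[X]}\psi+O(n)$.

A {\em word} is an alternating product $n^{-m}X_1X_2^TX_3\cdots X_{2m+1}$. A {\em word polynomial} is a linear combination of words.

\section{Statistical Assumptions}\label{sec:ass}

Our results involve three ingredients: a random model for the components, a Fisher information for each of them, and a recursion that couples the two.

\subsection{The signal model}

\begin{DEFI}
The low-rank component is $A=\sqrt n\,U\operatorname{diag}(a_1,\dots,a_r)V^T$, where $r/n\to\rho\in(0,1)$. The matrices $U,V$ are uniformly distributed among those with orthonormal columns, and $U$, $V$ and $(a_i)$ are independent. In probability, $\mu[A]$ converges weakly to a compactly supported law $\mu\ne\delta_0$, and $|A|^2\to v:=\int x^2d\mu$.

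The entries of $B$ are i.i.d.\ with a symmetric law $\nu\neq\delta_0$. We observe $Y=A+B$ on a set $\Omega$ that contains each position independently with probability $p\in(0,1]$. The objects $A,B,\Omega$ are independent.
\end{DEFI}

No moments of $\nu$ are required. Unless stated otherwise, $p=1$. We write $d=\rho(2-\rho)$.

The main example is the {\em Gaussian factor model} $A=\theta W$. Here $\theta>0$ and $W=LR^T/\sqrt n$, where $L,R$ are independent $n\times r$ standard Gaussian matrices. The limit of $\mu[W]$ has mass $1-\rho$ at zero and no other atoms~\cite{muller}.

\subsection{Two Fisher informations}

For $\tau>0$ let $J_\nu(\tau)=J(b+\sqrt\tau g)$ with $b\sim\nu$. The score of $b+\sqrt\tau g$ is $\E[g\mid b+\sqrt\tau g]/\sqrt\tau$, so $0<J_\nu(\tau)<1/\tau$. By Stam's inequality, $1/J_\nu(\tau)-\tau$ is nondecreasing.

The function $J_\nu(\tau)$ is jointly continuous in $\tau$ and in $\nu$ for weak convergence. Indeed, the density $f$ of $b+\sqrt\tau g$ and its derivative are pointwise continuous in $(\nu,\tau)$. Moreover $f'^2/f\le\tau^{-2}\int(y-b)^2\gamma_\tau(y-b)\,d\nu(b)$, where $\gamma_\tau$ is the Gaussian density. This bound is also pointwise continuous and has integral $1/\tau$, so generalized dominated convergence applies.

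For $\sigma>0$, the law $\mu[A+\sqrt\sigma G]$ converges to the free convolution $\mu_\sigma$ of $\mu$ with the semicircle law of variance $\sigma$~\cite{bg}. We use the following results of Biane~\cite{biane} and Voiculescu~\cite{voi}.

\begin{enumerate}
\item[(F1)] The law $\mu_\sigma$ has a compactly supported density $p_\sigma(x)$, continuous in $(\sigma,x)$. There is a bounded odd function $h$, the free score, with $\dv_{\mu_\sigma}\psi=\int\psi h\,d\mu_\sigma$ for all $C^1$ functions $\psi$. The free Fisher information is
\[
J_\mu(\sigma):=\int h^2d\mu_\sigma=\frac{4\pi^2}{3}\int p_\sigma^3\,dx.
\]
\item[(F2)] The function $1/J_\mu(\sigma)-\sigma$ is positive and nondecreasing (the free Stam inequality).
\item[(F3)] Every probability density $q$ satisfies $\frac{4\pi^2}{3}\int q^3\ge1/\int x^2q$ (the free Cram\'er--Rao inequality). In particular, $1/J_\mu(\sigma)-\sigma\le v$.
\item[(F4)] The entropy $\chi(\sigma)=\iint\log|x-y|\,d\mu_\sigma\,d\mu_\sigma$ has derivative $J_\mu(\sigma)/2$, and
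$\limsup_{\sigma\to0}\chi(\sigma)/|\log\sqrt\sigma|=-\sum_x\mu(\{x\})^2$.
\end{enumerate}

The next lemma explains why the low-rank component costs exactly its dimension. Its first step is a classical bound from tests of rank; see~\cite{schott}.

\begin{LEMM}[Dimension]\label{lem:dim}
For all $\sigma>0$ we have $\sigma J_\mu(\sigma)\ge1-d$. In the Gaussian factor model, $\liminf_{\sigma\to0}\sigma J_\mu(\sigma)=1-d$.
\end{LEMM}
{\em Proof.} Put $m=1-\rho$, so that $m^2=1-d$. Rotate so that the last $n-r$ columns of $A$ vanish, and let $X=A+\sqrt\sigma G$. Let $\Pi$ project onto the orthogonal complement of the first $r$ columns of $X$. Then $X-\Pi X$ has rank $r$. Since $\Pi$ is independent of the other columns, $\|\Pi X\|_F^2/\sigma$ is chi-squared with $(n-r)^2$ degrees of freedom. By the Eckart--Young theorem, the $n-r$ smallest of the $s_i$ satisfy $n^{-1}\sum s_i^2\le\sigma m^2+o(1)$.

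Let $mq$ be the restriction of $p_\sigma$ to the symmetric interval of mass $m$. We have shown that $\int x^2q\le\sigma m$. By (F1) and (F3),
\[
J_\mu(\sigma)\ge m^3\,\frac{4\pi^2}{3}\int q^3\ge\frac{m^2}{\sigma}.
\]
If $\sigma J_\mu(\sigma)\ge c$ for all small $\sigma$, then integration gives $\chi(\sigma)\le-c|\log\sqrt\sigma|+O(1)$. In the factor model, (F4) forces $c\le m^2$. \qed

\subsection{State evolution}

\begin{DEFI}
Set $\tau_0=v$, and for $t\ge0$ let
\begin{equation}\label{eq:se}
\sigma_t=\frac1{pJ_\nu(\tau_t)}-\tau_t,\qquad
\tau_{t+1}=\frac1{J_\mu(\sigma_t)}-\sigma_t,\qquad
\cE_t=\frac{\sigma_t\tau_{t+1}}{\sigma_t+\tau_{t+1}}.
\end{equation}
\end{DEFI}
The two update maps are positive and nondecreasing, and $\tau_1\le\tau_0$ by (F3). Hence all three sequences are nonincreasing. We write $\cE_*=\lim\cE_t$.

\section{The ESPIN Algorithm}\label{sec:alg}

Like SPIN, our method forms a proxy for a component from the current residual and then denoises it. It replaces each projection by a fitted score function whose divergence is normalized to one. This normalization cancels the error carried over from the previous half-step.

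Enumerate the positive rationals as $q_1,q_2,\dots$, and let the dictionary $\mathcal F_k$ be the span of $\sin(q_1x),\dots,\sin(q_kx)$. Each fit in Algorithm~\ref{alg} is a least-squares problem in $k$ variables with one linear constraint. If it is infeasible, we take the zero function.

\begin{algorithm}[ht]
\caption{Extrinsic SPIN (ESPIN)}\label{alg}
\begin{algorithmic}
\STATE Inputs: entries of $Y$ on $\Omega$, dictionary size $k$, last iteration $T$; optionally $v$
\STATE Initialize: $Z_0=0$, $\widehat\tau_0=v$
\FOR{$t=0,\dots,T$}
\STATE $S\leftarrow Y-Z_t$ on $\Omega$ \hfill\COMMENT{form residual}
\STATE $\phi\leftarrow\arg\min\{\sum_\Omega\phi(S_{ij})^2:\ \phi\in\mathcal F_k,\ n^{-2}\sum_\Omega\phi'(S_{ij})=1\}$ \hfill\COMMENT{fit entrywise score}
\STATE $F_t\leftarrow\phi(S)$ on $\Omega$ and $0$ elsewhere; \ $\widetilde A_t\leftarrow Z_t+F_t$ \hfill\COMMENT{form proxy}
\STATE $\psi\leftarrow\arg\min\{|\psi[\widetilde A_t]|^2:\ \psi\in\mathcal F_k,\ \dv_{\mu[\widetilde A_t]}\psi=1\}$ \hfill\COMMENT{fit spectral score}
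\STATE $\Psi_t\leftarrow\psi[\widetilde A_t]$; \ $Z_{t+1}\leftarrow\widetilde A_t-\Psi_t$ \hfill\COMMENT{update estimate}
\STATE $\widehat\sigma_t\leftarrow|F_t|^2-\widehat\tau_t$; \ $\widehat\tau_{t+1}\leftarrow|\Psi_t|^2-\widehat\sigma_t$ \hfill\COMMENT{only if $v$ is given}
\ENDFOR
\STATE return $Z_{T+1}$ and, if $v$ is given, $\widehat A=\widetilde A_T-\widehat\sigma_T\Psi_T/|\Psi_T|^2$
\end{algorithmic}
\end{algorithm}

\begin{THEO}[Main result]\label{thm:main}
Let $p\in(0,1]$, $T\ge0$ and $\epsilon>0$. For every sufficiently large fixed $k$, with probability tending to one as $n\to\infty$,
\[
\big|\,|Z_{T+1}-A|^2-\tau_{T+1}\big|\le\epsilon\qquad\text{and}\qquad
\big|\,|\widehat A-A|^2-\cE_T\big|\le\epsilon .
\]
\end{THEO}

Let $\mathrm{MMSE}_D$ be the minimum of $\E|P(Y)-A|^2$ over all matrices $P$ whose entries are polynomials of degree at most $D$. The coefficients may depend on $n$ and on the model in any way.

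\begin{THEO}[Optimality]\label{thm:opt}
Let $A$ follow the Gaussian factor model and let $p=1$. Suppose that $\nu$ has infinite support and a finite exponential moment. Then
\[
\liminf_{n\to\infty}\mathrm{MMSE}_D\ge\cE_D\quad\text{for all }D\ge1,
\qquad\text{and}\qquad
\lim_{D\to\infty}\limsup_{n\to\infty}\mathrm{MMSE}_D=\cE_* .
\]
\end{THEO}

For Gaussian noise of variance $\Delta$, we have $\sigma_t=\Delta$ and $\cE_*=\Delta-\Delta^2J_\mu(\Delta)$. This agrees with the known error of rotationally invariant denoising~\cite{mkmz,troiani}. For sparse errors we obtain the threshold.

\medskip
{\em Proof of Theorem~\ref{thm:threshold}.} (i) By scaling, $\tau J_\nu(\tau)\ge I:=I(s)$. Together with Lemma~\ref{lem:dim}, this gives
\[
\tau_{t+1}\le\frac d{1-d}\,\sigma_t\le\frac{d}{1-d}\cdot\frac{1-I}{I}\,\tau_t .
\]
The factor is less than one exactly when $d<I$. Now apply Theorem~\ref{thm:main}.

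(ii) By continuity of $J_\nu(1)$, there is a bounded symmetric law $\nu$ of infinite support with $\nu(\{0\})\ge1-s$ and $J_\nu(1)<d$. Put $\bar\sigma=1/J_\nu(1)-1$, which exceeds $(1-d)/d$. For $A=\theta W$, the product $\bar\sigma J_\mu(\bar\sigma)$ depends only on $\bar\sigma/\theta^2$. By Lemma~\ref{lem:dim}, it tends to $1-d$ along some sequence $\theta\to\infty$. So we can fix $\theta$ with $v\ge1$ and $1/J_\mu(\bar\sigma)-\bar\sigma\ge1$.

By monotonicity, $\tau_t\ge1$ and $\sigma_t\ge\bar\sigma$ for all $t$. Hence $\cE_*>0$, and Theorem~\ref{thm:opt} applies. \qed

\section{Analysis}

We expand every iterate in graph matrices indexed by series-parallel graphs. Series compositions look like Gaussian noise to an entrywise function. Parallel compositions look like Gaussian noise to a spectral function. Each half-step of ESPIN converts an error of one kind into an error of the other. For the converse, we show that other graphs do not help to estimate $A$.

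We use standard facts about Wick products~\cite{janson}: the product formula, the formulas for moments and cumulants as sums over pairings, and the equivalence of $L^q$ norms for polynomials of bounded degree.

\subsection{Diagrams}

Take independent standard Gaussian matrices $L,R\in\real^{n\times r}$ and finitely many {\em noise matrices} $\xi^1,\xi^2,\ldots\in\real^{n\times n}$. We consider multigraphs with {\em row}, {\em column} and {\em factor} vertices. A vertex $u$ has index range $n_u=n,n,r$, respectively. Each edge is colored by $L$ (row--factor), by $R$ (column--factor), or by a noise matrix (row--column).

A {\em diagram} $\alpha$ is such a graph with two terminals, a source and a sink, which may coincide. All other vertices are called {\em internal} and have positive even degree. Distinct terminals have odd degree, and so they are joined by a path. Define
\begin{equation}\label{eq:M}
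M_\alpha(i,j)=\Big(\frac{n_{\rm source}\,n_{\rm sink}}{\prod_u n_u}\Big)^{1/2}\sum_\ell\ :\!\prod_e g_{\ell(e)}\!:\,.
\end{equation}
The sum runs over all labelings $\ell$ of the vertices by indices, not necessarily injective, that send the source to $i$ and the sink to $j$. The variable $g_{\ell(e)}$ is the Gaussian entry specified by the color and labels of the edge $e$. The colons denote the Wick product. Swapping the terminals gives a diagram $\alpha^T$ with matrix $M_\alpha^T$.

We single out the following diagrams by simultaneous recursion.
\begin{itemize}
\item A {\em chain} is a series composition $\alpha_1\cdots\alpha_m$ of blocks.
\item A {\em strand} is a noise edge, or a chain of at least two blocks, from a row to a column.
\item A {\em block} is a single edge, or a parallel composition of an odd number (at least three) of strands. Either orientation is allowed.
\end{itemize}
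A {\em network} is a chain of one or more blocks from a row to a column.

By induction, every vertex of a chain lies on a simple path between its terminals. The vertices that separate the terminals are exactly the junctions between its blocks. The internal vertices of a strand induce a connected graph. Every factor vertex of a network has degree two.

Let $(\alpha,\beta)$ be the number of isomorphisms from $\alpha$ to $\beta$, acting on vertices and edges and preserving types, colors and terminals. This is an inner product on formal combinations $x$ of diagrams, and we extend $M_x$ linearly. The completed span of the networks is a Hilbert space $\cX\oplus\cZ$ with norm $\|\cdot\|$. Here $\cX$ is spanned by the networks with one block, and $\cZ$ by those with at least two.

\begin{LEMM}[Entries]\label{lem:mom}
(a) For diagrams from a row to a column, $\E M_\alpha(i,j)M_\beta(i,j)\to(\alpha,\beta)$.

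(b) Let $\zeta_\alpha$, indexed by the strands, be independent centered Gaussians of variance $(\alpha,\alpha)$. The $(i,j)$ entries of all networks converge jointly in moments. A strand converges to $\zeta_\alpha$, and a parallel block converges to the Wick product of the $\zeta_\alpha$ of its strands. The limits at $(i,j)$ and $(i',j')$ are independent if $i\ne i'$ and $j\neq j'$.
\end{LEMM}
{\em Proof.} A mixed moment is a sum over pairings of equally colored edges from different diagrams. A pairing identifies the endpoints of paired edges and so partitions the vertices into classes. It contributes a factor $n_u$ for each class without a terminal, and a factor $n_u^{-1/2}$ for each internal vertex.

Every internal vertex is identified with a vertex of another diagram. So the contribution is $O(n^{-1/2})$ unless each internal vertex lies in a class of exactly two internal vertices, in which case it is $1$. For two diagrams these pairings are the isomorphisms. This proves (a).

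In such a pairing, all edges at an internal vertex are paired with the edges at its partner. By connectivity, each strand is therefore matched isomorphically with a strand of another network that has the same terminal labels. This is the moment formula for the Wick products in (b). \qed

In particular, $\langle M_\alpha,M_\beta\rangle\to(\alpha,\beta)$ in probability for networks $\alpha,\beta$.

\begin{LEMM}[Products]\label{lem:prod}
Let the sink of $\alpha$ and the source of $\beta$ have the same type. Glue them into a vertex $w$.

(a) The matrix $M_\alpha M_\beta/\sqrt{n_w}$ is a combination of finitely many $M_\gamma$ with bounded coefficients.

(b) If $\alpha=\alpha_1\cdots\alpha_m$ is a chain and $\beta$ is a block with sink $j$, then
\[
\frac{M_\alpha M_\beta}{\sqrt{n_w}}=M_{\alpha\beta}+\sqrt{\frac{n_w}{n_j}}\,(\alpha_m^T,\beta)\,M_{\alpha_1\cdots\alpha_{m-1}}+\sum_\gamma O(n^{-1/2})M_\gamma .
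\]
The empty chain is a single vertex $u$. Its matrix is $\sqrt{n_u}$ times the identity.
\end{LEMM}
{\em Proof.} The product of two Wick products is a sum over partial pairings between the edges of $\alpha$ and those of $\beta$. Fix a partial pairing. Identify the endpoints of paired edges, remove these edges, and {\em delete} every class that has no remaining edge and contains no terminal of the glued graph. Degrees keep their parity, so the result is a diagram $\gamma$. By (\ref{eq:M}), the pairing contributes $cM_\gamma$, where
\[
c^2=\prod_{C\text{ deleted}}n_C^{\,2-\#C}\prod_{C\text{ kept}}n_C^{\,1-\#C}.
\]
Any endpoint of a paired edge, other than $w$, lies in a class of size at least two. So the only class that can have a positive exponent is a deleted singleton $\{w\}$.

Suppose first that $\{w\}$ is not a deleted class. Then $c=O(1)$. Moreover $c=O(n^{-1/2})$ unless all kept classes are singletons. In the setting of (b), assume that they are, and that some edge of $\beta$ is paired. Take an endpoint other than $w$ and follow a path in $\beta$ from it to $j$ that avoids $w$. Each successive vertex meets a paired edge, so its class is deleted and all of its edges are paired. But the class of $j$ is kept. Hence the pairing is empty, and it gives $M_{\alpha\beta}$.

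Now suppose that $\{w\}$ is deleted. On any path in $\beta$ from $w$ to its sink, the first vertex in a kept class meets a paired edge. That class has a negative exponent, so $c=O(1)$. This proves (a).

For (b), we have $c=O(n^{-1/2})$ unless exactly one kept class is not a singleton, and this class and all deleted classes other than $\{w\}$ are pairs. Write the kept pair as $\{u,u'\}$ with $u\in\alpha$ and $u'\in\beta$. Every path from $w$ to $j$ in $\beta$ meets $u'$. Since $\beta$ is a block, $u'=j$. Every other vertex of $\beta$ can be reached from $w$ without meeting $j$, so it is deleted.

The pairing thus maps $\beta$ isomorphically onto a subgraph of $\alpha$ that contains $w$ and is attached to the rest only at $u$. This subgraph is a final segment of the chain. It has no separating vertex, so it is $\alpha_m$. There are $(\alpha_m^T,\beta)$ such pairings, each with $c^2=n_w/n_j$. \qed

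\subsection{Two Gaussian equivalences}

Call a sequence of $n\times n$ matrices {\em equivariant} if its entries are polynomials of bounded degree in the Gaussians, and it transforms like $W=LR^T/\sqrt n$ under signed permutations of the three index sets.

Such a matrix is a combination of finitely many $M_\alpha$. To see this, expand an entry in Wick monomials. The sign changes force the parity condition, and the permutations group the monomials into sums over injective labelings. Inclusion--exclusion expresses these through the sums (\ref{eq:M}). By Lemma~\ref{lem:mom}(a), $\E|X|^2$ is comparable to the sum of the squared coefficients when $n$ is large.

An equivariant matrix $X$ is {\em regular}, with {\em symbol} $x$, if $x$ is a finite combination of networks and $\E|X-M_x|^2\to0$. For example, $W$ is regular with symbol in $\cZ$.

\begin{LEMM}[Polynomial maps]\label{lem:poly}
(a) Let $Z_1,\dots,Z_m$ be regular with symbols $z_l\in\cZ$. The entries of $(Z_1,\dots,Z_m,\xi)$ converge to $(\zeta,\xi)$, both in moments and in empirical law. Here $\zeta$ is centered Gaussian with covariances $(z_l,z_{l'})$ and is independent of $\xi$. If $\phi$ is an odd polynomial, then $\phi(Z_1,\dots,Z_m,\xi)$ is regular. The $\cZ$-component of its symbol is $\sum_l\E[\partial_l\phi(\zeta,\xi)]z_l$.

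(b) Let $X_1,\dots,X_m$ be regular with symbols $x_l\in\cX$. Every word polynomial in $W,X_1,\dots,X_m$ is regular, and the $\cX$-component of its symbol lies in the span of the $x_l$. The inner products of these symbols do not change if the $X_l$ are replaced by jointly Gaussian matrices with i.i.d.\ entries and covariances $(x_l,x_{l'})$, independent of $W$.
\end{LEMM}
{\em Proof.} (a) By the equivalence of $L^q$ norms we may take $Z_l=M_{z_l}$. Convergence then follows from Lemma~\ref{lem:mom}(b). Expand $\phi(\zeta,\xi)$ in Wick products of the $\zeta_\alpha$. Only odd orders occur. By the same lemma, replacing each Wick product by its network changes an entry by $o(1)$ in $L^2$. The noise edges and the terms of order at least three lie in $\cX$. Gaussian integration by parts gives the remaining linear terms.

(b) By Lemma~\ref{lem:prod}(a) we may take $X_l=M_{x_l}$. A word is a normalized product of the letters $L,R,M_{x_l}$ and their transposes. Multiply one letter at a time using Lemma~\ref{lem:prod}(b). The error terms keep coefficients $O(n^{-1/2})$ by Lemma~\ref{lem:prod}(a).

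The limit is a combination of chains of letters, with coefficients that depend only on $\rho$ and the $(x_l,x_{l'})$. A chain of one letter from a row to a column is some $x_l$, and the longer chains lie in $\cZ$. Isomorphisms preserve junctions. Hence chains of different lengths are orthogonal, and the inner product of two chains of equal length is the product of the inner products of their letters. So all inner products depend only on $\rho$ and the $(x_l,x_{l'})$. Combinations of noise edges are a special case, and they give the Gaussian matrices. \qed

We extend symbols by continuity. A sequence of random matrices $X$ {\em has symbol} $x\in\cX\oplus\cZ$ if, for each $\epsilon>0$, some finite combination $x'$ of networks satisfies
\[
\|x-x'\|\le\epsilon,\qquad \limsup_n\Pr(|X-M_{x'}|>\epsilon)\le\epsilon .
\]
Symbols are linear, and inner products of matrices converge in probability to those of their symbols. If $X$ can be approximated in this sense by matrices that have symbols, then those symbols converge to a symbol of $X$.

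We now realize the model on this probability space. Write $B=b(\xi^1)$ with $b$ odd and monotone, and $\Omega=\{(i,j):|\xi^2_{ij}|\le c_p\}$ for a suitable $c_p\le\infty$. Let $A$ have the singular vectors of $W$, with the singular values in the same order.

The nonzero part of the limiting spectrum of $W$ has no atoms. So the singular values of $A$ are, up to $o(1)$ in mean square, a bounded monotone function of those of $W$. Hence $A$ can be approximated by matrices $q[W]$ with $q$ an odd polynomial. By Lemma~\ref{lem:poly}(b) with $m=0$, the matrix $A$ has a symbol $a\in\cZ$, and $\|a\|^2=v$.

\begin{LEMM}[Lipschitz maps]\label{lem:lip}
Let $\phi,\psi\in\mathcal F_k$.

(a) Let $E$ have symbol $e\in\cZ$ with $\|e\|^2=\tau>0$. The empirical law of $(E_{ij},\xi_{ij})$ converges in probability to that of $(\sqrt\tau g,\xi)$. The matrix $1_\Omega\,\phi(B+E)$ has a symbol. Its squared norm is $p\,\E\phi(b+\sqrt\tau g)^2$, and its $\cZ$-component is $p\,\E[\phi'(b+\sqrt\tau g)]\,e$, where $b\sim\nu$.

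(b) Let $X$ have symbol $x\in\cX$ with $\|x\|^2=\sigma>0$. Then $\mu[A+X]\to\mu_\sigma$ in probability. The matrix $\psi[A+X]$ has a symbol. Its squared norm is $\int\psi^2d\mu_\sigma$, and its $\cX$-component is $(\dv_{\mu_\sigma}\psi)\,x$.
\end{LEMM}
{\em Proof.} Both maps are Lipschitz for $|\cdot|$, and the asserted limits are continuous in the data. So we may assume that $E$ and $X$ are regular and that $A=q[W]$.

(a) The function $(u,\xi)\mapsto1\{|\xi^2|\le c_p\}\phi(b(\xi^1)+u)$ is odd, bounded and almost everywhere continuous. Approximate it by odd polynomials in the Gaussian $L^2$ space. By Lemma~\ref{lem:poly}(a) and uniform integrability, the mean square error at $(E_{ij},\xi_{ij})$ converges to the Gaussian one. For a polynomial $f$, the coefficient of $e$ is $\E\partial_uf=\E[uf]/\tau$. This expression passes to the $L^2$ limit.

(b) The even moments of $\mu[A+X]$ are inner products of word polynomials. By Lemma~\ref{lem:poly}(b) they converge to those of $\mu_\sigma$, which has compact support. Approximate $\psi$ in $C^1$, on an interval containing that support, by odd polynomials $f$. Then $|\psi[A+X]-f[A+X]|^2\to\int(\psi-f)^2d\mu_\sigma$.

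The $\cX$-component of $f[A+X]$ is a multiple of $x$, and we may compute it with $X=\sqrt\sigma G$. Gaussian integration by parts gives
\begin{equation}\label{eq:stein}
\E\langle f[A+\sqrt\sigma G],\sqrt\sigma G\rangle\to\sigma\dv_{\mu_\sigma}f .
\end{equation}
So the multiple is $\dv_{\mu_\sigma}f$. Let $f\to\psi$. \qed

{\em Proof of Theorem~\ref{thm:main}.} Define
\[
J^k_\nu(\tau)=\max_{\phi\in\mathcal F_k}\frac{(\E\phi'(b+\sqrt\tau g))^2}{\E\phi(b+\sqrt\tau g)^2},\qquad
J^k_\mu(\sigma)=\max_{\psi\in\mathcal F_k}\frac{(\dv_{\mu_\sigma}\psi)^2}{\int\psi^2d\mu_\sigma}.
\]
These continuous functions are the squared norms of the projections of the two scores onto $\mathcal F_k$. The sines span a dense subspace of the odd $L^2$ functions of any symmetric law. Hence $J^k_\nu\uparrow J_\nu$ and $J^k_\mu\uparrow J_\mu$, locally uniformly by Dini's theorem.

Let $\sigma^k_t,\tau^k_t$ solve (\ref{eq:se}) with $J^k$ in place of $J$. For large $k$ they are positive and finite through step $T$, and they converge to $\sigma_t,\tau_t$ as $k\to\infty$.

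We claim that $E_t=A-Z_t$ has a symbol $e_t\in\cZ$ with $\|e_t\|^2=\tau_t^k$. For $t=0$, take $e_0=a$. Suppose the claim holds at step $t$.

The residual is $B+E_t$. By Lemma~\ref{lem:lip}(a), the Gram matrix and constraint vector of the first fit converge in probability. The limiting Gram matrix is positive definite, because the limiting law has a density. So the fitted $\phi$ converges to the deterministic minimizer, which has $p\,\E\phi'=1$ and $p\,\E\phi^2=1/(pJ^k_\nu(\tau_t^k))$. Hence $F_t$ has symbol $e_t+x_t$ with $x_t\in\cX$ and $\|x_t\|^2=\sigma_t^k$.

It follows that $\widetilde A_t-A=F_t-E_t$ has symbol $x_t$. By Lemma~\ref{lem:lip}(b), the second fit converges in the same way. So $\Psi_t$ has symbol $x_t+e_{t+1}$, where $e_{t+1}\in\cZ$ and
\[
\|e_{t+1}\|^2=1/J^k_\mu(\sigma^k_t)-\sigma_t^k=\tau^k_{t+1}.
\]
Since $E_{t+1}=\Psi_t-(\widetilde A_t-A)$, the claim follows.

Finally, $\widehat\sigma_T\to\sigma^k_T$. Thus $\widehat A-A$ has symbol $(1-c)x_T-ce_{T+1}$ with $c=\sigma^k_T/(\sigma^k_T+\tau^k_{T+1})$. Its squared norm is $\sigma^k_T\tau^k_{T+1}/(\sigma^k_T+\tau^k_{T+1})$. Let $k\to\infty$. \qed

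\subsection{The converse}

In the next two lemmas we assume that $p=1$ and
\begin{equation}\label{eq:polymodel}
A=\theta W,\qquad B=b(\xi)+\sqrt\Delta\,G,
\end{equation}
where $b$ is an odd polynomial, $\Delta>0$, and $\xi,G$ are noise matrices. Then $A$ and $B$ are regular, with symbols in $\cZ$ and $\cX$. We use the same letter for a regular matrix and its symbol.

A diagram is {\em plain} if it runs from a row to a column and all its edges have color $G$. For plain $\alpha$, let $T_\alpha$ be the sum (\ref{eq:M}) with the Wick product replaced by the ordinary product of the corresponding entries of $Y$. If $\alpha$ is a network, then $T_\alpha$ is built from $Y$ by words and odd entrywise products. Let $\mathcal T_D$ be the span of the $T_\alpha$ over plain networks with at most $D$ edges.

\begin{LEMM}[Networks cannot beat the recursion]\label{lem:alg}
Every $Q\in\mathcal T_D$ is regular and satisfies $\|A-Q\|^2\ge\cE_D$.
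\end{LEMM}
{\em Proof.} Start from $\cZ_0=\{0\}$ and define the following spaces.
\begin{itemize}
\item $\cU_t$ consists of the odd entrywise polynomials in $Y$ and elements of $\cZ_t$.
\item $\cX_t$ consists of the elements of $\cU_t$ with symbol in $\cX$.
\item $\cW_t$ consists of the word polynomials in $Y$ and elements of $\cX_t$.
\item $\cZ_{t+1}$ consists of the elements of $\cW_t$ with symbol in $\cZ$.
\end{itemize}
These spaces increase with $t$. By Lemma~\ref{lem:poly}, their elements are regular. That lemma also shows that the $\cZ$-component of an element of $\cU_t$ lies in $\real A+\cZ_t$, and that the $\cX$-component of an element of $\cW_t$ lies in $\real B+\cX_t$. Since $Y=A+B$, we obtain
\[
\cU_t=\real Y+\cZ_t+\cX_t,\qquad\cW_t=\real Y+\cX_t+\cZ_{t+1}.
\]
Thus $\cU_t\subset\cW_t\subset\cU_{t+1}$. Induction on the number of edges gives $\mathcal T_D\subset\cW_D$.

We prove by induction that $\operatorname{dist}^2(A,\cZ_t)\ge\tau_t$ and $\operatorname{dist}^2(B,\cX_t)\ge\sigma_t$. The first bound holds for $t=0$.

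Suppose that it holds for $t$. Let $X\in\cX_t$ be a polynomial in $Y$ and $Z_1,\dots,Z_m\in\cZ_t$. Let $E$ be $A$ minus its projection onto the span of the $Z_l$, so that $\tau:=\|E\|^2\ge\tau_t$. The matrix $H=B+E-X$ is an entrywise polynomial in $B+E$ and the $Z_l$. It satisfies $(H,E)=\tau$, because $B,X\in\cX$.

By Lemma~\ref{lem:poly}(a), the entries of $B$, $E$ and $(Z_l)$ are independent in the limit, and that of $E$ is Gaussian. The conditional mean of this Gaussian given the arguments of $H$ has norm $\tau\sqrt{J_\nu(\tau)}$. By Cauchy--Schwarz, $\|H\|^2\ge1/J_\nu(\tau)$. Hence
\[
\|B-X\|^2=\|H\|^2-\tau\ge1/J_\nu(\tau)-\tau\ge\sigma_t .
\]

Next let $Z\in\cZ_{t+1}$ be a word polynomial in $Y$ and $X_1,\dots,X_m\in\cX_t$. Now let $E$ be $B$ minus its projection onto the span of the $X_l$, so that $\sigma:=\|E\|^2\ge\sigma_t$. The matrix $H=A+E-Z$ is a word polynomial in $A+E$ and the $X_l$, and $(H,E)=\sigma$.

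By Lemma~\ref{lem:poly}(b), we may compute $\|H\|$ and $(H,E)$ with $E$ and $(X_l)$ replaced by independent Gaussian matrices. Average $H$ over the $X_l$. This preserves $(H,E)$ and does not increase $\|H\|$. By Wick's formula, the average is a word polynomial in $A+E$ whose coefficients are polynomials in $1/n$ and the moments of $\mu[A+E]$. So it is asymptotic to $f[A+E]$ for a fixed odd polynomial $f$. By (\ref{eq:stein}), $\dv_{\mu_\sigma}f=1$. By (F1), $\|H\|^2\ge1/J_\mu(\sigma)$. Hence
\[
\|A-Z\|^2=\|H\|^2-\sigma\ge\tau_{t+1},
\]
which completes the induction.

Finally, write $Q=cY+X+Z$ with $X\in\cX_D$ and $Z\in\cZ_{D+1}$. By orthogonality,
\[
\|A-Q\|^2=\|(1-c)A-Z\|^2+\|cB+X\|^2\ge(1-c)^2\tau_{D+1}+c^2\sigma_D\ge\cE_D .
\]
\qed

\begin{LEMM}[Other graphs do not help]\label{lem:red}
We have $\liminf_n\mathrm{MMSE}_D\ge\inf_{Q\in\mathcal T_D}\|A-Q\|^2$.
\end{LEMM}
{\em Proof.} The {\em Appell polynomial} of a monomial $Y_{e_1}\cdots Y_{e_m}$ is the coefficient of $t_1\cdots t_m$ in the formal series
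\[
\exp\Big(\sum_lt_lY_{e_l}\Big)\Big/\,\E\exp\Big(\sum_lt_lY_{e_l}\Big).
\]
Three properties follow from this definition. The polynomial equals the monomial plus terms of lower degree. Its conditional mean given $G$ is $\Delta^{m/2}:\!G_{e_1}\cdots G_{e_m}\!:$. Its inner product with a random variable $K$ is the joint cumulant $\kappa(Y_{e_1},\dots,Y_{e_m},K)$.

For plain $\alpha$, let $H_\alpha$ be obtained from $T_\alpha$ by replacing each monomial with its Appell polynomial.

\medskip
{\em Step 1: If $\alpha$ is plain and $\beta$ is any network, then $\E\langle H_\alpha,M_\beta\rangle=O(1)$. It tends to zero unless $\alpha$ is a network.}

Expand each entry of $Y$ in Wick monomials. Each edge of $\alpha$ becomes one of two things. A {\em signal edge} is a path of colors $L,R$ through its own factor vertex, with weight of order $n^{-1/2}$. An {\em error edge} is an odd bundle of parallel noise edges. The cumulant is a sum over pairings of the Gaussians that have no pair inside one Wick monomial and that connect every edge of $\alpha$ to $\beta$.

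A pairing partitions the vertices into classes. It contributes $O(n^{\omega/2})$, where
\[
\omega=\sum_C\big(2\cdot1\{C\text{ has no terminal}\}-\#\{\text{internal vertices in }C\}\big).
\]
Call a pair between two signal edges a {\em link}. A link sits at one factor class and at one row or column class. Each signal edge carries two Gaussians, so the links join the signal edges into strings. By connectivity no string is closed, and both ends of each string are paired with edges of $\beta$.

Consider a factor class with $c\ge1$ strings and $l$ links. It contains $c+l$ vertices from signal edges. It contains $c$ vertices of $\beta$, since these have degree two. Its term in $\omega$ is therefore $2-2c-l$. Move the contribution $-1$ of each link to the row or column class of that link. The factor class is left with $2-2c\le0$.

Every row or column class $C$ contains a vertex of $\alpha$. There are three cases.
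\begin{itemize}
\item $C$ contains a terminal. Its term is at most zero, with equality only if it has no internal vertex and no link.
\item $C$ has no terminal and contains a vertex of $\beta$. Its term is at most zero, with equality only if it has one vertex of each diagram and no link.
\item $C$ contains no vertex of $\beta$. Error edges connected by pairs have their endpoints in the same two classes, and they must connect to an edge of $\beta$. So no error edge meets $C$, and $C$ has a link. Its term is at most $2-1-1=0$, with equality only if $C$ is a single vertex of degree two.
\end{itemize}
Thus $\omega\le0$.

Suppose $\omega=0$. The equality cases show that $\alpha$ arises from $\beta$ by two substitutions. Each two-edge path through a factor vertex is replaced by a path, namely its string. Each maximal bundle of parallel noise edges is replaced by a nonempty bundle, whose size has the same parity because error edges are odd. Both substitutions turn networks into networks. This proves Step 1.

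\medskip
{\em Step 2: The optimal polynomial has bounded coefficients.}

Let $P$ attain $\mathrm{MMSE}_D$. It is an orthogonal projection of $A$, so $\E|P|^2=O(1)$. It is unique, and therefore equivariant under signed permutations of rows and columns. These symmetries preserve the law of $Y$, so they commute with the passage to Appell polynomials. Hence $P=\sum c_\alpha(n)H_\alpha$, summed over plain diagrams with at most $D$ edges. Writing $m(\alpha)$ for the number of edges, we have
\begin{equation}\label{eq:cond}
\E[P\mid G]=\sum c_\alpha(n)\,\Delta^{m(\alpha)/2}M_\alpha .
\end{equation}
By Jensen's inequality and Lemma~\ref{lem:mom}(a), the $c_\alpha(n)$ are bounded. Pass to a subsequence that attains $\liminf\mathrm{MMSE}_D$ and along which they converge.

\medskip
{\em Step 3: Removing the networks.}

For a plain network $\alpha$, write $T_\alpha=H_\alpha+\sum c_{\alpha\gamma}(n)H_\gamma$, summed over plain $\gamma$ with fewer edges. Conditioning on $G$ keeps exactly the plain diagrams in the expansion of an equivariant matrix. Since $T_\alpha$ is regular, (\ref{eq:cond}) applied to $T_\alpha$ shows that $c_{\alpha\gamma}(n)$ converges, with limit zero unless $\gamma$ is a network.

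Eliminate the networks from $P$ in decreasing order of their number of edges. We obtain a fixed $Q\in\mathcal T_D$ such that $P-Q=\sum c'_\alpha(n)H_\alpha$, where all coefficients are bounded and those of networks tend to zero.

By Step 1, $\E\langle P-Q,M_\beta\rangle\to0$ for every network $\beta$. The matrix $A-Q$ is regular and $\E|P-Q|^2$ is bounded. So $\E\langle P-Q,A-Q\rangle\to0$, and
\[
\E|A-P|^2=\E|A-Q|^2+\E|P-Q|^2+o(1)\ge\|A-Q\|^2+o(1).
\]
\qed

{\em Proof of Theorem~\ref{thm:opt}.} The error of a polynomial of degree at most $D$ depends only on the first $2D$ moments of $\nu$. We first match these moments by a law of the form (\ref{eq:polymodel}).

Write $\nu$ as the law of $b_0(\xi)$ with $b_0$ odd. Consider the smooth map
\[
(b,\Delta)\mapsto\big(\E(b(\xi)+\sqrt\Delta g)^{2j}\big)_{j=1}^D
\]
on odd functions $b\in L^{2D}$. It is a polynomial in $\Delta$. Its derivative at $(b_0,0)$ in the directions $b_0^{2i-1}$, $1\le i\le D$, is the matrix $(2j\,\E b_0^{2i+2j-2})$. This matrix is nonsingular because $\nu$ has infinite support.

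Odd polynomials are dense among the odd functions in $L^{2D}$. So the derivative is also nonsingular in some odd polynomial directions $f_1,\dots,f_D$. Take an odd polynomial $b$ near $b_0$ and a small $\Delta>0$. By the implicit function theorem, adding a small combination of the $f_i$ to $b$ restores the first $2D$ moments exactly. The resulting law $\nu'$ can be made arbitrarily close to $\nu$.

Lemmas~\ref{lem:alg} and~\ref{lem:red}, applied to $\nu'$, give $\liminf\mathrm{MMSE}_D\ge\cE_D(\nu')$. Let $\nu'\to\nu$. By continuity of the two Fisher informations, $\cE_D(\nu')\to\cE_D(\nu)$. This proves the lower bound.

For the upper bound, fix $T$. The exponential moment makes polynomials dense in $L^2$ of the law of $b_0(\xi)+\sqrt\tau g$. They are also dense in $L^2(\mu_\sigma)$. Run Algorithm~\ref{alg} with fixed odd polynomials that satisfy the limiting constraints and nearly minimize the limiting objectives. Use the limiting constant in the final step.

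The output is a polynomial of fixed degree, so we may replace $\nu$ by a law $\nu'$ that matches enough moments. The induction in the proof of Theorem~\ref{thm:main} then applies, with Lemma~\ref{lem:poly} and (\ref{eq:stein}) in place of Lemma~\ref{lem:lip}. The limiting error is as close to $\cE_T$ as we wish. Let $T\to\infty$. \qed

\section{Applications}\label{sec:app}

\subsection{Dense noise and missing entries}

Gross errors usually come together with small noise on every entry, and some entries may not be observed. ESPIN handles both without modification.

\begin{COROLLARY}[Stable recovery]\label{cor:stable}
Let $\nu=\nu_0*N(0,\Delta)$, where $\nu_0$ is symmetric and $\nu_0(\{0\})\ge1-s$. If $pI(s)>d$, then
\[
\tau_t\le\eta^tv+\frac{d\,\Delta}{pI(s)-d},\qquad\text{where }\ \eta=\frac{d\,(1-pI(s))}{(1-d)\,pI(s)}<1 .
\]
\end{COROLLARY}
{\em Proof.} We have $J_\nu(\tau)=J_{\nu_0}(\tau+\Delta)\ge I(s)/(\tau+\Delta)$. By Lemma~\ref{lem:dim},
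\[
\tau_{t+1}\le\frac d{1-d}\Big(\frac{\tau_t+\Delta}{pI(s)}-\tau_t\Big).
\]
Solve this linear recurrence. \qed

\subsection{Compressive measurements}

We return to the setting of~\cite{spin}, in which only linear measurements of the sum are available.

\begin{COROLLARY}[Compressive robust PCA]
Let $\nu$ have finite variance and $\nu(\{0\})\ge1-s$. Suppose that we observe $(\delta+o(1))n^2$ independent Gaussian measurements of $A+B$, where
\[
\rho(2-\rho)+1-I(s)<\delta\le1 .
\]
For each $\epsilon>0$, an iteration tuned to $\mu$ and $\nu$ estimates $A$ and $B$ to within $\epsilon$ in $|\cdot|$, with probability tending to one. It uses a bounded number of singular value decompositions and applications of the measurement operator and its adjoint.
\end{COROLLARY}
{\em Proof.} Note that $I:=I(s)>d$. Fix $\delta'$ with $d+1-I<\delta'<\delta$. For $\Delta>0$, run ESPIN on $Y=A+B+\sqrt\Delta G$, with each fitted function replaced by its deterministic limit. The iterates are then Lipschitz functions of $Y$, uniformly in $n$.

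The proof of Theorem~\ref{thm:main} and Gaussian integration by parts give $|F_T|^2\to\lambda:=\sigma_T^k+\tau_T^k$ and $\langle F_T,\sqrt\Delta G\rangle\to\Delta$. So the denoiser $Y-\Delta F_T/\lambda$ estimates $A+B$ with limiting error $\Delta-\Delta^2/\lambda$. We have $\sigma_T+\tau_T\le(\tau_T+\Delta)/I$, and by Corollary~\ref{cor:stable} the limit of this bound is at most $\Delta/(I-d)$. For large $T$ and $k$, the error is therefore at most $\delta'\Delta$.

Use these denoisers in AMP. We apply the state evolution theorem of Berthier, Montanari and Nguyen~\cite{bmn}, conditionally on $(A,B)$. It concerns uniformly Lipschitz denoisers whose normalized correlations, with each other and with the signal, converge under Gaussian inputs. It states that the input to the $j$th denoiser behaves as the signal plus $\sqrt{\Delta_j}G$ for uniformly pseudo-Lipschitz test functions. Here $\delta\Delta_{j+1}$ is the limiting error of the $j$th denoiser.

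The correlations are locally bounded and equicontinuous in the noise covariance, so every subsequence has a further subsequence along which they converge. The errors at the levels $\Delta_j$ were computed above and do not depend on the subsequence. Thus $\Delta_{j+1}\le(\delta'/\delta)\Delta_j$, and $\Delta_j\to0$. The last denoiser estimates $A+B$, and by Corollary~\ref{cor:stable} its iterate $Z_{T+1}$ estimates $A$. \qed

\section{Discussion}

We have shown that a first-order iteration separates a low-rank matrix from sparse errors whenever $\rho(2-\rho)<I(s)$, and that polynomials of bounded degree cannot go further in the worst case. The role of incoherence between secants is taken over by an orthogonality between the two kinds of error that the iteration produces.

{\bf\em The meaning of recovery.} Our guarantees fix the precision and let $n$ grow. We do not prove exact recovery at finite $n$, and we give no rate in $n$. The dictionary size depends on $\mu$, $\nu$ and the precision.

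{\bf\em Scope of the converse.} Theorem~\ref{thm:opt} is unconditional, but it concerns polynomials of bounded degree and fully observed matrices with Gaussian factors. It is not a lower bound for all polynomial-time algorithms. Counting parameters would allow recovery up to $\rho(2-\rho)=1-s$, and $I(s)$ can be much smaller: $I(0.1)\approx0.70$~\cite{djm}. We do not determine the error of unrestricted estimators in the region between these curves.

{\bf\em Other models.} The symmetry of the errors gives the parity condition on diagrams, and the randomness of the singular vectors places $A$ in $\cZ$. For deterministic singular vectors, the entries of $A$ need not be asymptotically Gaussian. It is open what replaces (\ref{eq:se}) in that case.

\end{document}
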